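# The degrees-of-freedom region of MIMO X networks with arbitrary antennas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the degrees-of-freedom (DoF) region of every single-hop MIMO network with independent unicast messages and generic channels. The numbers of nodes, the number of antennas at each node and the connectivity are arbitrary. This covers X networks, K-user interference channels, and cellular uplinks and downlinks. The region is a rational polytope that can be computed from the antenna numbers and the connectivity. As a consequence, the spatial scale invariance, duality, diversity and linearity conjectures hold for all these networks.

## 1. Introduction

### 1.1 Model

There are $M$ transmitters $i$ with $A_i$ antennas, $N$ receivers $j$ with $B_j$ antennas, and a set $E$ of links $e=ji$. The sets $E_i$ and $E_j$ of links at a node are nonempty. When a link $e$ appears in a formula, $i$ and $j$ denote its endpoints. Receiver $j$ observes

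$$Y_j(t)=\sum_{e\in E_j}H_e(t)X_i(t)+Z_j(t),$$

where $Z_j$ is standard complex Gaussian noise and each input has average power at most $P$. All nodes know the channel $H=(H_e)$. We consider two models.

- **Constant:** $H$ is fixed. Statements hold for Lebesgue-almost every $H$.
- **Time-varying:** the $H(t)$ are i.i.d., have a density, and satisfy $\mathbb E\log(1+\|H\|)<\infty$.

Each link carries an independent message $W_e$ from $i$ to $j$. The DoF region $\mathcal D$ is the closure of the set of $d\in\mathbb R_{\ge0}^E$ for which rates $d_e\log P+o(\log P)$ are achievable. Interference channels and cellular networks arise by setting $d_e=0$ on the interfering links. Put

$$r_i=\sum_{e\in E_i}d_e,\qquad c_j=\sum_{e\in E_j}d_e .$$

### 1.2 Previous results

Sun, Geng, Gou and Jafar [1] list four conjectured properties of generic networks, identified by Jafar: spatial scale invariance (see also [2]), duality, diversity and linearity. The best previous results that we know of concern particular families.

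- **X networks.** Cadambe and Jafar [3] proved the outer bound $r_i+c_j-d_{ji}\le\max(A_i,B_j)$ and found the single-antenna sum DoF. The sum DoF is also known for equal antenna numbers and for scaled SIMO and MISO networks [1]. The whole region is known for two transmitters and two receivers [4, 5]. For larger networks there are inner bounds [6], but the region was unknown even with single antennas.
- **Interference and cellular networks.** The region is known when all nodes have the same number of antennas and each transmitter has one message [7, 8]. For symmetric networks with unequal antenna numbers, the DoF per user is known in many cases [2, 9–12]. Wang, Sun and Jafar [10] conjectured that the "decomposition bound" is optimal in most of the over-constrained regime. Liu and Yang [11] solved the under-constrained regime and a set of antenna ratios in the over-constrained one. They also sketched a proof for all ratios when there are two cells.

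### 1.3 New results

Call an integer vector $(v,u,\rho)=((v_i),(u_j),(\rho_e))$ a **profile** of $H$ if there are spaces of column vectors $V_i\subseteq\mathbb C^{A_i}$ and of row vectors $U_j\subseteq(\mathbb C^{B_j})^*$ with

$$\dim V_i=v_i,\qquad \dim U_j=u_j,\qquad \operatorname{rank}(U_jH_eV_i)\le\rho_e .$$

A profile involves one channel use and no decodability requirement. The set of profiles is the same for all $H$ outside a proper algebraic set (Section 2). Let $\mathcal P$ be its convex hull.

**Theorem 1.** *In both channel models, the DoF region is*

$$\boxed{\ \mathcal D^*=\{\,d\ge0:\ (r,c,d)\in\mathcal P\,\}.\ }$$

*It is a rational polytope, computable from $(E,A_i,B_j)$ by a finite algorithm. In the time-varying model, every point of it is approached by linear beamforming over finitely many channel uses.*

**Corollary 2 (the four conjectures).** *For every network of Section 1.1:*

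1. *Multiplying all antenna numbers by an integer $s\ge1$ multiplies $\mathcal D$ by $s$.*
2. *The reciprocal network has the same region.*
3. *Constant and time-varying channels have the same region.*
4. *Linear schemes are DoF-optimal over time-varying channels.*

The theorem also gives closed formulas.

**Corollary 3.** *If every node has $A$ antennas, the Cadambe–Jafar outer bound is the whole region:*

$$\mathcal D=\{d\ge0:\ r_i+c_j-d_{ji}\le A\text{ for all }ji\in E\}.$$

**Corollary 4.** *Consider a fully connected uplink or downlink with $G$ cells, $K$ users per cell, $A$ antennas per user and $B$ per base station. If $KA^2+B^2\le K(G-1)AB$, the DoF per user is $AB/(KA+B)$.*

This range contains the entire over-constrained regime. The case $K=1$ is the $G$-user interference channel, and it proves the conjecture of [10] with no exceptions.

**Corollary 5.** *Consider a fully connected X network with $M,N\ge2$, $A$ antennas per transmitter and $B$ per receiver. Its sum DoF is*

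$$\frac{MNAB}{MA+(N-1)B}\quad\text{if } MA^2+B^2\le MAB,$$

$$\frac{MNB}{M+N-1}\quad\text{if } 1\le \frac BA\le1+\frac1{N(M-1)}.$$

*Duality gives the corresponding statements for $A\ge B$.*

For example, take $M=N=3$, $A=6$, $B=7$. The sum DoF is $63/5$, which exceeds the bound $117/10$ of [1, Theorem 3] for symmetric beamforming without symbol extensions. By [1, Theorem 2], splitting the transmitters into single antennas gives only $189/16$, and splitting the receivers gives $126/11$. So one-sided decomposability can fail even in an over-constrained network.

We make no claim about multi-hop networks or multicast messages.

### 1.4 Methods and credit

We encode the network as a quiver representation and use ideas from Schofield's theory of general representations [13].

The converse is an entropy inequality with side information. It is proved by the splitting method for Brascamp–Lieb inequalities [14]. Related inequalities without side information, and their connection to quivers, appear in [15, 16]. Sun [17] recently used generic subspace geometry for a different problem, symmetric distributed computation.

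The main new idea is in the achievability proof. We write the channel as the value of a rational matrix function of an artificial variable $z$. Interference becomes polynomial in $z$, while desired signals are distinguished by their poles, much as in cross-subspace alignment [18]. Monomial alignment [7, 19] is then applied to the coefficients of this function instead of to the channel entries.

## 2. Quiver formulation

### 2.1 General representations

A *quiver* is a finite directed graph, here without oriented cycles. A *representation* $R$ assigns a complex vector space $R_x$ to each vertex and a linear map $R_a:R_x\to R_y$ to each arrow $a:x\to y$. A *subrepresentation* is a family of subspaces preserved by these maps. Write $\dim R$ for the vector of dimensions and $|R|$ for its sum. The representations of dimension $\alpha$ form a vector space $\mathrm{Rep}(\alpha)$, on which $\mathrm{GL}(\alpha)=\prod_x\mathrm{GL}(\alpha_x)$ acts by change of bases.

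For representations $G,G'$ of dimensions $\gamma,\gamma'$, consider

$$\partial_{G,G'}:\bigoplus_x\mathrm{Hom}(G_x,G'_x)\to\bigoplus_{a:x\to y}\mathrm{Hom}(G_x,G'_y),\qquad \varphi\mapsto(\varphi_yG_a-G'_a\varphi_x)_a .$$

Its kernel is $\mathrm{Hom}(G,G')$. The dimension of its source minus that of its target is

$$\langle\gamma,\gamma'\rangle=\sum_x\gamma_x\gamma'_x-\sum_{a:x\to y}\gamma_x\gamma'_y .$$

A *flag of type* $(\gamma_1,\dots,\gamma_m)$ is a chain of subrepresentations $0=S_0\subseteq\dots\subseteq S_m=R$ with $\dim S_k/S_{k-1}=\gamma_k$. Since flag varieties are projective, the representations having a flag of a given type form a Zariski-closed set. There are finitely many such sets. Call $R$ **general** if it lies in none of the proper ones.

A type that occurs in a general representation thus occurs in every representation. The variety of pairs (representation, flag) has dimension $\dim\mathrm{Rep}(\alpha)+\sum_{k<l}\langle\gamma_k,\gamma_l\rangle$. Hence every such type satisfies

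$$\sum_{k<l}\langle\gamma_k,\gamma_l\rangle\ge0. \tag{1}$$

Let $\mathcal N(\alpha)$ be the convex hull of the dimension vectors of the subrepresentations of a general $R\in\mathrm{Rep}(\alpha)$.

If the spaces at the vertices are graded by *levels* $1,\dots,m$, call a representation *triangular* when its maps send level $l$ into the sum of the levels $k\le l$.

**Lemma 6.** *Let $\beta\in\mathcal N(\alpha)$ be rational. There are dimension vectors $\gamma_k$ and rational numbers $1\ge\omega_1\ge\dots\ge\omega_m\ge0$ with*

$$\alpha=\sum_k\gamma_k,\qquad\beta=\sum_k\omega_k\gamma_k,$$

*and with the following property.*

*$(*)$ For any integers $a_k\ge0$, take graded spaces whose level $k$ has dimension $a_k\gamma_k$. The representations isomorphic to triangular ones are Zariski dense in $\mathrm{Rep}(\sum_k a_k\gamma_k)$.*

*Proof.* Fix a general $R$. Among all ways of writing $\beta$ as an average of vectors $\dim S$ with $S\subseteq R$, maximize the average of $|S|^2$. This finite linear program has a rational optimum. By duality, there is a vector $\theta$ such that every $S$ used in the optimum maximizes

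$$F(S)=|S|^2+\theta\cdot\dim S .$$

If $S,S'$ are incomparable, then $F(S+S')+F(S\cap S')>F(S)+F(S')$. So the maximizers of $F$ form a chain $S_1\subsetneq\dots\subsetneq S_{m-1}$. Put $S_0=0$, $S_m=R$, $G_k=S_k/S_{k-1}$ and $\gamma_k=\dim G_k$. Since $\beta$ is a rational average of the $\dim S_k$, it has the required form.

For $1\le k<m$, the linear function

$$\theta_k(S)=\theta\cdot\dim S+2|S_k||S|=F(S)-(|S|-|S_k|)^2+|S_k|^2$$

has $S_k$ as its unique maximizer. Hence $\theta_k$ is positive on nonzero quotients of $S_k$ and negative on nonzero subrepresentations of $R/S_k$.

Suppose $k<l$ and a homomorphism $G_k\to G_l$ has nonzero image $I$. Then $0<\theta_k(I)\le\theta_{l-1}(I)<0$, which is impossible. Thus $\partial_{G_k,G_l}$ is injective and $\langle\gamma_k,\gamma_l\rangle\le0$ for all $k<l$. By (1), all these maps are bijective.

Now consider $(g,R')\mapsto g\cdot R'$, with $R'$ triangular, at the point $(1,\bigoplus_kG_k^{\oplus a_k})$. Modulo triangular representations, its differential is a direct sum of copies of the maps $\partial_{G_k,G_l}$ with $k<l$. The differential is therefore surjective, which proves $(*)$. ∎

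### 2.2 The quiver of a network

Take one vertex for each transmitter, each link and each receiver. Each link gives two arrows:

$$i\xleftarrow{\ q_e\ }e\xrightarrow{\ p_e\ }j .$$

Set $\alpha_i=\alpha_e=A_i$ and $\alpha_j=B_j$, and write $\mathcal N=\mathcal N(\alpha)$. A channel defines a representation $R(H)$ by $q_e=I$ and $p_e=H_e$. Every representation with invertible $q_e$ is isomorphic to some $R(H)$. Thus $R(H)$ is general for $H$ outside a proper algebraic set.

A subrepresentation of $R(H)$ consists of subspaces with $S_e\subseteq S_i$ and $H_eS_e\subseteq S_j$. Take $S_i=V_i$ and $S_j=U_j^\perp$. Then, when all $\rho_e\le v_i$, the vector $(v,u,\rho)$ is a profile exactly if $(v_i;\,v_i-\rho_e;\,B_j-u_j)$ is the dimension of a subrepresentation. Values $\rho_e>v_i$ impose no further condition. In particular, the set of profiles is the same for all general $R(H)$.

Define

$$\beta(d)=(r_i;\ r_i-d_e;\ B_j-c_j).$$

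Call a weight vector $\theta$ on the vertices *allowed* if $\theta_j\le0$ at every receiver.

**Lemma 7.** *For $d\ge0$ the following are equivalent:*

1. *$d\in\mathcal D^*$;*
2. *$\beta(d)\in\mathcal N$;*
3. *$\theta\cdot\beta(d)\le\max_{\beta\in\mathcal N}\theta\cdot\beta$ for every allowed $\theta$.*

*Proof.* In any subrepresentation we may replace $S_e$ by $0$, or $S_j$ by the whole space. So within $\mathcal N$, a link coordinate can be lowered to any nonnegative value, and a receiver coordinate can be raised to any value up to $B_j$.

Assume statement 1, and write $(r,c,d)$ as an average of profiles. Replacing each $\rho_e$ by $\min(\rho_e,v_i)$ gives a point of $\mathcal N$. Lowering its link coordinates to $r_i-d_e\ge0$ gives statement 2.

Statement 2 clearly implies 1 and 3. Under statement 3, separation gives a point of $\mathcal N$ that agrees with $\beta(d)$ except that its receiver coordinates may be smaller. Raising them gives statement 2. ∎

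It follows that $\mathcal D^*$ is a rational polytope. To compute it, write $\beta\hookrightarrow\alpha$ if a general representation of dimension $\alpha$ has a subrepresentation of dimension $\beta$. Schofield [13, Theorems 3.3 and 5.4] proved that, for $0\le\beta\le\alpha$,

$$\beta\hookrightarrow\alpha\iff\langle\beta',\alpha-\beta\rangle\ge0\ \text{ for all }\beta'\hookrightarrow\beta .$$

Together with $\alpha\hookrightarrow\alpha$, this is a finite integer recursion for $\mathcal N$, and hence for $\mathcal D^*$.

## 3. The converse

### 3.1 A single-letter inequality

Write $\mathrm{Ent}$ for Shannon entropy. Write $[\xi]$ for the vector $\xi$ with all real and imaginary parts rounded down. For a subspace $V$, let $\pi_V$ be the orthogonal projection onto $V^\perp$, and put $\xi/V=[\pi_V\xi]$. We use two standard facts.

- If $\xi$ is a fixed linear function of $\xi_1,\dots,\xi_k$, then $[\xi]$ has boundedly many possible values given $[\xi_1],\dots,[\xi_k]$. Its conditional entropy is therefore $O(1)$.
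- If $\xi$ lies in a fixed $k$-dimensional space and $\mathbb E\|\xi\|^2=O(P)$, then $\mathrm{Ent}([\xi])\le k\log(2+P)+O(1)$.

Fix $H$. Let the tuples $(X_i,(\Omega_e)_{e\in E_i})$ be finitely valued and independent across $i$, with $\sum_i\mathbb E\|X_i\|^2\le P$. In this subsection put $Y_j=\sum_{e\in E_j}H_eX_i$ and $\Lambda=\log(2+P)$. Define

$$\eta_i=\mathrm{Ent}([X_i]),\qquad\eta_e=\mathrm{Ent}([X_i]\mid\Omega_e),\qquad\eta_j=\mathrm{Ent}\big([Y_j]\mid(\Omega_e)_{e\in E_j}\big).$$

For a representation $G$, let $f_G(\theta)=\max_{G'\subseteq G}\theta\cdot\dim G'$.

**Proposition 8.** *For every allowed $\theta$,*

$$\theta\cdot\eta\le f_{R(H)}(\theta)\,\Lambda+C(H,\theta),$$

*where the constant does not depend on $P$ or on the random variables.*

*Proof.* For subrepresentations $S\subseteq S'$ of $R(H)$, define

$$\begin{aligned}
\eta_i(S,S')&=\mathrm{Ent}(X_i/S_i\mid X_i/S'_i),\\
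\eta_e(S,S')&=\mathrm{Ent}(X_i/S_e\mid X_i/S'_e,\ \Omega_e),\\
\eta_j(S,S')&=\mathrm{Ent}\big(Y_j/S_j\mid(X_i/S'_e,\ \Omega_e)_{e\in E_j}\big).
\end{aligned}$$

Then $\eta=\eta(0,R(H))$. Put $G=S'/S$ and $\delta=\dim G$. Constants below depend only on $H$, $\theta$ and the subrepresentations involved. We need three properties.

**(a) Size.** At every vertex, $0\le\eta_x(S,S')\le\delta_x\Lambda+O(1)$.

Indeed, up to bounded error, the conditioning determines the projected vector apart from a component of dimension $\delta_x$. At a receiver this uses $H_eS'_e\subseteq S'_j$, which makes $\pi_{S'_j}Y_j$ a linear function of the vectors $\pi_{S'_e}X_i$.

**(b) Splitting.** If $S\subseteq S^\circ\subseteq S'$ and $\theta$ is allowed, then

$$\theta\cdot\eta(S,S')\le\theta\cdot\eta(S,S^\circ)+\theta\cdot\eta(S^\circ,S')+O(1).$$

At transmitters and links, the chain rule gives additivity up to $O(1)$. At a receiver, let $J'$ and $J^\circ$ be the conditioning variables associated with $S'$ and $S^\circ$. Then

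$$\eta_j(S,S')=\eta_j(S^\circ,S')+\mathrm{Ent}(Y_j/S_j\mid Y_j/S^\circ_j,\,J')+O(1).$$

The pair $(Y_j/S_j^\circ,J')$ has bounded entropy given $J^\circ$. So the last entropy is at least $\eta_j(S,S^\circ)-O(1)$. Now multiply by $\theta_j\le0$.

**(c) Arrows.** If the map $G_e\to G_y$ is injective, where $y=i$ or $y=j$, then $\eta_e(S,S')\le\eta_y(S,S')+O(1)$.

For $y=i$, injectivity says $S'_e\cap S_i=S_e$. Thus $\pi_{S_e}X_i$ is a linear function of $\pi_{S'_e}X_i$ and $\pi_{S_i}X_i$. Since $S'_e\subseteq S'_i$,

$$\eta_e(S,S')\le\mathrm{Ent}(X_i/S_i\mid X_i/S'_e)+O(1)\le\eta_i(S,S')+O(1).$$

For $y=j$, injectivity says $S'_e\cap H_e^{-1}S_j=S_e$. Thus $\pi_{S_e}X_i$ is a linear function of $\pi_{S'_e}X_i$, $\pi_{S_j}Y_j$ and the other inputs. Let $J$ consist of $X_i/S'_e$, $\Omega_e$ and all variables of the other transmitters. By independence,

$$\eta_e(S,S')=\mathrm{Ent}(X_i/S_e\mid J)\le\mathrm{Ent}(Y_j/S_j\mid J)+O(1)\le\eta_j(S,S')+O(1).$$

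We now prove, by induction on $|G|$, that for all allowed $\theta$,

$$\theta\cdot\eta(S,S')\le f_G(\theta)\Lambda+O(1). \tag{2}$$

By (a), we may ignore coordinates outside the support of $\delta$. This also settles the case $G=0$.

*Case 1: some $0\ne G'\ne G$ attains $f_G(\theta)$.* Then $f_{G'}(\theta)=f_G(\theta)$ and $f_{G/G'}(\theta)=0$. Apply (b) and the induction hypothesis.

*Case 2: both $0$ and $G$ attain it.* Then $\theta$ lies in the polyhedral cone

$$\mathcal C=\{\theta:\ \theta\cdot\delta=0,\ \ \theta\cdot\dim G'\le0\text{ for all }G'\subseteq G\}.$$

All members of $\mathcal C$ are allowed, because a line in $G_j$ is a subrepresentation. The cone is pointed, because $G$ has a flag with one-dimensional quotients. So it suffices to prove $\theta\cdot\eta(S,S')\le O(1)$ when $\theta$ spans an extreme ray.

Suppose Case 1 does not apply to this $\theta$. Then $\theta$ is interior to $\mathcal C$ within the hyperplane $\delta^\perp$. That hyperplane must be a line, so $\delta$ is supported on two vertices. Also $G$ is indecomposable, since a proper direct summand would have weight zero. Two vertices are joined by at most one arrow. Hence $G$ is an isomorphism $G_e\to G_y$ between lines, and $\theta$ is a positive multiple of $(1,-1)$. Apply (c).

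*Case 3: only $0$ attains it.* Raise one coordinate of $\theta$ until a second subrepresentation first attains the maximum. The new vector $\theta'$ has $f_G(\theta')=0$. It is therefore allowed, and it falls under Case 1 or 2. Since entropies are nonnegative, (2) for $\theta'$ implies (2) for $\theta$.

*Case 4: only $G$ attains it.* Lower one coordinate $x$ by the least amount $t$ that produces a second maximizer. The new vector $\theta'$ falls under Case 1 or 2. By (a),

$$\theta\cdot\eta(S,S')\le(\theta'\cdot\delta+t\delta_x)\Lambda+O(1)=f_G(\theta)\Lambda+O(1).\qquad∎$$

### 3.2 Proof that $\mathcal D\subseteq\mathcal D^*$

Fix an allowed $\theta$, and let $f=\max_{\beta\in\mathcal N}\theta\cdot\beta\ge0$. Consider codes of length $n\to\infty$ with rates $R_e$ and vanishing error probability. All entropies below are conditioned on the entire channel sequence. Put

$$\bar X_i(t)=[X_i(t)],\qquad\bar Y_j(t)=\Big[\sum_{e\in E_j}H_e(t)\bar X_i(t)\Big],$$

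$$h_i=\mathrm{Ent}(\bar X_i^n),\qquad h_e=\mathrm{Ent}(\bar X_i^n\mid W_e),\qquad h_j=\mathrm{Ent}\big(\bar Y_j^n\mid(W_e)_{e\in E_j}\big).$$

Let $W$ denote all messages. Rounding errors are bounded and $\mathbb E\log(1+\|H\|)<\infty$. The Gaussian entropy bound therefore gives

$$I(W;Y^n\mid\bar X^n)=O(n),\qquad I(W;Y_j^n\mid\bar Y_j^n)=O(n),\qquad\mathrm{Ent}(\bar Y_j^n)\le nB_j\log P+O(n),$$

with constants independent of $P\ge2$. By Fano's inequality, $\mathrm{Ent}(W\mid\bar X^n)$ and $\mathrm{Ent}((W_e)_{e\in E_j}\mid\bar Y_j^n)$ are $O(n)$. Each $\bar X_i^n$ is a function of the messages of transmitter $i$. Consequently

$$\begin{aligned}
h_i/n&=\sum_{e\in E_i}R_e+O(1),\\
h_e/n&=\sum_{e'\in E_i}R_{e'}-R_e+O(1),\\
h_j/n&\le B_j\log P-\sum_{e\in E_j}R_e+O(1).
\end{aligned}\tag{3}$$

At time $t$, condition on the past rounded inputs of all transmitters. The tuples $(\bar X_i(t),(W_e)_{e\in E_i})$ remain independent across $i$. Let $\eta(t)$ be their entropy vector, with $\Omega_e=W_e$, and let $P_t$ be their total conditional second moment. The chain rule gives $h_x=\sum_t\mathbb E\eta_x(t)$ at transmitters and links, and $h_j\ge\sum_t\mathbb E\eta_j(t)$ at receivers. Thus

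$$\theta\cdot h\le\sum_t\mathbb E\,\theta\cdot\eta(t).$$

The average of $\mathbb EP_t$ over time is at most some $P'=O(P)$. For a constant channel with $R(H)$ general, Proposition 8 and Jensen's inequality give

$$\theta\cdot h/n\le f\log(2+P')+C(H,\theta).$$

For a time-varying channel, let $C(H,\theta)$ be the least constant valid for Gaussian-integer inputs. It is measurable in $H$, being a supremum over countably many finitely supported rational distributions. Choose $C_0$ so that $\Pr(C(H,\theta)>C_0)\le\varepsilon$. In the exceptional slots, discard the nonpositive receiver terms. This gives $\theta\cdot\eta(t)\le C_1\log(2+P_t)$, with $C_1$ independent of $H$. Jensen's inequality now gives

$$\theta\cdot h/n\le f\log(2+P')+C_0+C_1\varepsilon\log(2+P'/\varepsilon).$$

In either model, insert (3), divide by $\log P$, and let $P\to\infty$ and then $\varepsilon\to0$. We obtain $\theta\cdot\beta(d)\le f$. Lemma 7 gives $d\in\mathcal D^*$. ∎

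## 4. Exact alignment over a function field

Let $\Pi_n$ denote the polynomials in $z$ of degree less than $n$, with $\Pi_0=0$.

### 4.1 A lemma on polynomial matrices

**Lemma 9.** *Consider a finite bipartite graph with input vertices $x$ and output vertices $y$. Give each vertex an integer length $n_x$ or $n_y\ge0$, with $n_x\le n_y$ on every edge $xy$. Suppose there is a complex linear isomorphism*

$$\bigoplus_x\Pi_{n_x}\to\bigoplus_y\Pi_{n_y}$$

*whose blocks vanish off the edges. Then there is one whose block on each edge is multiplication by a polynomial of degree at most $n_y-n_x$.*

*Proof.* A nonzero term in the determinant gives integers $\phi_a\ge0$ on the edges whose sum at each vertex is its length. By alternately adding and subtracting around cycles, we can make their support a forest. Discard all other edges, and all vertices of length zero. On a forest the vertex sums determine the $\phi_a$, as one sees by removing leaves.

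Choose distinct complex numbers $t_a$. On the edge $a=xy$, temporarily use the map

$$\psi\mapsto(z-t_a)^{n_y-1}\,\psi\Big(t_a+\frac{\epsilon}{z-t_a}\Big)=\sum_{k<n_x}\epsilon^k\,\frac{\psi^{(k)}(t_a)}{k!}\,(z-t_a)^{n_y-1-k}. \tag{4}$$

Expand the total determinant by Cauchy–Binet, over sets of pairs $(a,k)$. A set can contribute only if the number of its pairs at each vertex equals the length of that vertex. It must then have exactly $\phi_a$ pairs on each edge. So the lowest power of $\epsilon$ comes only from the set $\{(a,k):k<\phi_a\}$. Up to sign, its coefficient is a product of one determinant for each vertex.

At an input, this determinant is nonzero by Hermite interpolation.

At an output of length $n$, we need the polynomials $(z-t_a)^{n-1-k}$, $k<\phi_a$, to span $\Pi_n$. Suppose a linear functional $\lambda$ kills them. The polynomial $t\mapsto\lambda((z-t)^{n-1})$ has degree less than $n$ and has $\sum_a\phi_a=n$ zeros, counted with multiplicity. It vanishes identically, so $\lambda=0$.

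Thus the maps (4) give an isomorphism for some $\epsilon\ne0$. Identify $\Pi_n$ with the binary forms of degree $n-1$. Then (4) is an invertible linear substitution $\sigma_a$ of the two variables, followed by multiplication by a form of degree $n_y-n_x$. Since the graph is a forest, we can choose substitutions at the vertices with $\sigma_y\sigma_a\sigma_x^{-1}=\mathrm{id}$ on every edge. Substitutions preserve products. After these changes of basis, every block is a multiplication map. ∎

### 4.2 The construction

**Proposition 10.** *Let $d\in\mathcal D^*$ be rational. There are an integer $T\ge1$ with all $D_e=Td_e$ integral, a finite list of indeterminates $\kappa$, and matrices $\hat H_e$, $F_e$, $L_j$ over $\mathbb Q(\kappa,z)$, of sizes $B_j\times A_i$, $A_i\times D_e$, $B_j\times B_j$, with the following properties.*

1. *Let $g_i,g_j$ range over invertible matrices. The rational map*
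$$\tau=(\kappa,z,(g_i),(g_j))\ \longmapsto\ H(\tau)=\big(g_j\hat H_e(\kappa,z)g_i^{-1}\big)_e$$
*has dense image in the space of channels.*

2. *For $b=(b_e)$, with $b_e$ of length $D_e$, put*
$$\mathcal O_j(b)=L_j\sum_{e\in E_j}\hat H_e\sum_{e'\in E_i}F_{e'}b_{e'} .$$
*The matrix of $\mathcal O_j$ has entries in $\mathbb Z[\kappa,z]$, of degree less than $T$ in $z$.*

3. *If $b$ has entries in $\mathbb C[\kappa]$ and $\mathcal O_j(b)=0$, then $b_e=0$ for all $e\in E_j$.*

The single-antenna case shows the idea. There $\hat H_e=p_e/q_e$, where $q_e$ has degree $Td_e$ and $p_e$ has degree $T(1-c_j-r_i+d_e)$. The latter degree is nonnegative exactly when the Cadambe–Jafar bound holds.

*Proof.* Apply Lemma 6 to $\beta=\beta(d)$. Choose $T$ so that all $n_k=T\omega_k$ and all $D_e$ are integers. At each vertex $x$, assign $\gamma_{k,x}$ of the $\alpha_x$ coordinates to level $k$. Define two spaces:

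- $\mathsf V_x$: column vectors whose level-$k$ coordinates lie in $\Pi_{n_k}$;
- $\mathsf U_x$: row vectors whose level-$k$ coordinates lie in $\Pi_{T-n_k}$.

Then $\dim\mathsf V=T\beta$ and $\dim\mathsf U=T(\alpha-\beta)$.

Call a polynomial matrix *admissible* if its block with row level $k$ and column level $l$ is zero for $k>l$, and has degree at most $n_k-n_l$ for $k\le l$. Admissible matrices map $\mathsf V$-spaces into $\mathsf V$-spaces. Acting on the right, they map $\mathsf U$-spaces into $\mathsf U$-spaces. For admissible $q_e,p_e$, define

$$\Phi_i:\mathsf V_i\oplus\bigoplus_{e\in E_i}\mathsf V_e\to\bigoplus_{e\in E_i}\mathsf V_i,\qquad(v,(v_e))\mapsto(q_ev_e-v)_e,$$

$$\Psi_j:\mathsf U_j\oplus\bigoplus_{e\in E_j}\mathsf U_i\to\bigoplus_{e\in E_j}\mathsf U_e,\qquad(u,(y_e))\mapsto(up_e-y_eq_e)_e .$$

Both maps are square, because $Tr_i=\sum_{E_i}D_e$ and $Tc_j=\sum_{E_j}D_e$.

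**Step 1: each $\Phi_i$ is invertible for some admissible choice.**

The formula for $\Phi_i$ makes sense for any representation $S$ of dimension $T\beta$. Its invertibility is Zariski open and invariant under isomorphism. It holds when $S_i=\bigoplus_{e\in E_i}\mathbb C^{D_e}$ and $q_e$ is the inclusion of all summands except the $e$-th. By $(*)$ with $a_k=n_k$, it holds for some triangular representation on the graded spaces $\mathsf V_x$.

Apply Lemma 9, with one vertex for each polynomial coordinate and with edges at the positions permitted in admissible matrices. We obtain admissible $q_e$ and $m_e$ such that

$$(v,(v_e))\mapsto(q_ev_e-m_ev)_e$$

is invertible. After a small perturbation, the constant diagonal blocks of each $m_e$ are invertible. Then $m_e^{-1}$ is admissible, by the finite geometric series for a block triangular matrix. The admissible matrices $m_e^{-1}q_e$ make $\Phi_i$ invertible.

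**Step 2: each $\Psi_j$ is invertible for some admissible choice.**

For a representation $C$ of dimension $T(\alpha-\beta)$, consider

$$\bigoplus_{e\in E_j}C_e\to C_j\oplus\bigoplus_{e\in E_j}C_i,\qquad(\xi_e)\mapsto\Big(\sum_ep_e\xi_e,\ (-q_e\xi_e)_e\Big).$$

This is invertible when $C_j=\bigoplus_{e\in E_j}\mathbb C^{D_e}$ and $C_e=C_i\oplus\mathbb C^{D_e}$, with the natural maps. By $(*)$ with $a_k=T-n_k$, it is invertible for some triangular representation on the dual spaces $\mathsf U_x^*$.

Its transpose sends level $k$ only to levels $l\ge k$. The corresponding lengths differ by $(T-n_l)-(T-n_k)=n_k-n_l\ge0$. Lemma 9 therefore gives admissible $p_e,q_e$ that make $\Psi_j$ invertible.

**Step 3: the channel.**

From now on, let the coefficients of all admissible $p_e,q_e$ be independent indeterminates $\kappa$. Take all polynomial spaces over $\mathbb K=\mathbb Q(\kappa)$. By Steps 1 and 2, the determinants of all $\Phi_i$ and $\Psi_j$ are nonzero polynomials in $\kappa$. So all these maps are invertible over $\mathbb K$.

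For fixed $z$ and varying $\kappa$, the values $(q_e(z),p_e(z))$ range over all triangular representations of dimension $\alpha$. By $(*)$ with $a_k=1$, their $\mathrm{GL}(\alpha)$-translates are dense. In particular $\det q_e\ne0$. Set

$$\hat H_e=p_eq_e^{-1}.$$

The map $(q_e,p_e)_e\mapsto(p_eq_e^{-1})_e$ is onto the space of channels, and changes of basis at link vertices cancel in it. This proves property 1.

**Step 4: the precoders.**

Invertibility of $\Phi_i$ shows that

$$\mathsf V_i\to\bigoplus_{e\in E_i}\mathsf V_i/q_e\mathsf V_e$$

is an isomorphism, and that the $e$-th summand has dimension $D_e$. Let $\mathsf F_e\subseteq\mathsf V_i$ be the preimage of that summand. Let the columns of $F_e$ be a $\mathbb K$-basis of $\mathsf F_e$. Then

$$\mathsf F_e\cap q_e\mathsf V_e=0,\qquad\hat H_e\mathsf F_{e'}\subseteq p_e\mathsf V_e\subseteq\mathsf V_j\quad(e'\in E_i,\ e'\ne e). \tag{5}$$

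Thus all interference at receiver $j$ lies in $\mathsf V_j$.

**Step 5: the desired signals are independent modulo $\mathsf V_j$.**

Suppose $v_e\in\mathsf F_e$ and $w=\sum_{e\in E_j}\hat H_ev_e\in\mathsf V_j$. Put $\xi_e=q_e^{-1}v_e$, a vector of rational functions. For every $(u,(y_e))$ in the domain of $\Psi_j$,

$$\sum_e(up_e-y_eq_e)\xi_e=uw-\sum_ey_ev_e\in\Pi_{T-1}.$$

Let $\xi$ be a level-$k$ coordinate of some $\xi_e$. Since $\Psi_j$ is surjective, $\xi\,\Pi_{T-n_k}\subseteq\Pi_{T-1}$. If $n_k<T$, this forces $\xi\in\Pi_{n_k}$.

Let $\xi'$ consist of the remaining coordinates of $\xi_e$, those with $n_k=T$. The corresponding columns of $q_e$ form a matrix $q'$ that is constant in $z$ and has full column rank. By what we just proved, $q'\xi'$ differs from $v_e$ by an element of $\mathsf V_i$, so its entries lie in $\Pi_T$. Applying a constant left inverse of $q'$ shows that the entries of $\xi'$ lie in $\Pi_T$ too.

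Therefore $\xi_e\in\mathsf V_e$. By (5), $v_e=0$ for every $e\in E_j$.

**Step 6: the received signals fit in $T$ dimensions per antenna.**

Replace $T$ by $T+1$ in the definition of the spaces $\mathsf U_x$, keeping the $n_k$ fixed. The domain of the enlarged map $\Psi_j$ now exceeds its target in dimension by $B_j$. Choose $B_j$ linearly independent elements $(u,(y_e))$ of its kernel.

Record the coefficient of $z^{T-n_k}$ in each level-$k$ coordinate. A kernel element for which all these coefficients vanish lies in the kernel of the original $\Psi_j$, so it is zero. Our $B_j$ elements thus have independent leading coefficient vectors, and so they are independent over $\mathbb K(z)$. Since $y_e=u\hat H_e$, their components $u$ are already independent over $\mathbb K(z)$. Take these as the rows of an invertible matrix $L_j$.

The degree bounds on $u$ and $y_e$ give

$$L_j\mathsf V_j\subseteq\Pi_T^{B_j},\qquad L_j\hat H_e\mathsf V_i\subseteq\Pi_T^{B_j}.$$

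Multiplying $L_j$ by a suitable nonzero element of $\mathbb Z[\kappa]$ clears denominators and gives property 2.

By (5), Step 5 and the invertibility of $L_j$, property 3 holds for $b$ with entries in $\mathbb K$. After equating coefficients of $z$, it is a statement about a linear system over $\mathbb K$. It therefore persists over $\mathbb C(\kappa)$. ∎

## 5. Achievability

Rational points are dense in $\mathcal D^*$. So it suffices to achieve each rational $d\in\mathcal D^*$. Take the data of Proposition 10.

Let $\mu_\nu$ be the number of monomials in $\kappa$ of degree at most $\nu$. Let $\nu_0$ bound the degrees in $\kappa$ of the entries of all $\mathcal O_j$. Message $e$ supplies $D_e\mu_\nu$ data symbols, which are the coefficients of a vector $b_e(\kappa)$ of $D_e$ polynomials of degree at most $\nu$.

When the channel equals $H(\tau)$, transmitter $i$ sends a multiple of

$$g_i\sum_{e\in E_i}F_e(\kappa,z)\,b_e(\kappa),$$

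and receiver $j$ applies $L_j(\kappa,z)g_j^{-1}$. With a common multiplier at all transmitters, the result is that multiple of $\mathcal O_j(b)(\kappa,z)$, plus noise. Each coordinate of $\mathcal O_j(b)$ is a combination of the same

$$n=T\mu_{\nu+\nu_0}$$

monomials in $(\kappa,z)$. By property 3, its coefficients determine the desired data. Also

$$D_e\mu_\nu/n\to d_e\quad\text{as }\nu\to\infty. \tag{6}$$

It remains to recover those coefficients.

By property 1, the map $\tau\mapsto H(\tau)$ is a submersion on a dense Zariski-open set whose image has full measure. Hence a measurable set of channels is null if and only if its preimage is null.

**Time-varying channels.** Give $\tau$ a standard Gaussian reference law. The induced law of $H(\tau)$ is equivalent to Lebesgue measure. In slot $t$, use an independent shared random seed to draw $\tau(t)$ from the conditional reference law given $H(\tau)=H(t)$. The $\tau(t)$ are then independent and have densities.

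Use the same data in $n$ slots. The $n\times n$ matrix that evaluates our monomials at the points $(\kappa(t),z(t))$ has a nonzero polynomial as its determinant. So it is almost surely invertible. By Fubini's theorem, the $n$ seeds can be fixed in advance while keeping this property. Each receiver can then linearly recover its desired symbols, free of interference.

To meet the power constraint, silence any slot whose precoding matrices have norm above a threshold. For a large enough threshold, with probability at least $1-\varepsilon$ no slot of a block is silenced and all decoding matrices also have norm below the threshold. The receivers know which blocks these are. Coding across blocks gives each data symbol rate $(1-\varepsilon)\log P-O(1)$ per block. By (6), linear schemes approach $d$.

**Constant channels.** We use Kleinbock's theorem [20, Theorem 1.1]: a complex analytic map whose coordinates, together with $1$, are linearly independent over $\mathbb R$ is extremal. Apply it to our nonconstant monomials, and note that almost every point has algebraically independent coordinates. We get the following statement.

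> For almost every $(\kappa,z)$ and every $\varepsilon>0$, there is $c>0$ such that every nonzero integer combination of the $n$ monomials, with coefficients bounded by $Q$, has modulus at least $cQ^{-(n-2)/2-\varepsilon}$.

Almost every channel equals $H(\tau)$ for some $\tau$ at which all our matrices are defined and this statement holds for every $\nu$. Fix such a $\tau$.

Choose the data symbols uniformly from $\{0,\dots,Q-1\}$, and use the multiplier $Q^{(n-2)/2+2\varepsilon}$. The power is $O(Q^{n+4\varepsilon})$. The polynomials $\mathcal O_j(b)$ have integer coefficients of size $O(Q)$. So in each coordinate, distinct polynomials give received values separated by at least a constant times $Q^\varepsilon$. The noise has fixed covariance. Each receiver therefore recovers $\mathcal O_j(b)$, and hence its data, with error probability tending to zero as $Q\to\infty$.

Fano's inequality and independent random outer codes give rates $(1-o(1))D_e\mu_\nu\log Q$. This achieves DoF $D_e\mu_\nu/(n+4\varepsilon)$, which approaches $d_e$ by (6). There are countably many rational $d$, so one null set of channels covers all exceptions.

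Together with Sections 2 and 3, this proves Theorem 1. ∎

## 6. Proofs of the corollaries

**Corollary 2.** Statements 3 and 4 are part of Theorem 1. Transposing the channel exchanges $V_i$ with $U_j$, and $r$ with $c$, in the definition of $\mathcal D^*$. This proves statement 2.

For statement 1, Lemma 7 reduces the claim to $\mathcal N(s\alpha)=s\mathcal N(\alpha)$.

Let $\beta\in\mathcal N(\alpha)$ be rational. By $(*)$ with all $a_k=s$, a general representation of dimension $s\alpha$ has a flag of type $(s\gamma_1,\dots,s\gamma_m)$. The vector $s\beta$ is an average of the dimensions of its members. So $s\beta\in\mathcal N(s\alpha)$.

Conversely, let $\beta'\hookrightarrow s\alpha$, and let $R\in\mathrm{Rep}(\alpha)$ be general. Then $R^{\oplus s}$ has a subrepresentation of dimension $\beta'$. Intersect it with the chain $R\subset R^{\oplus2}\subset\dots\subset R^{\oplus s}$. The $s$ successive quotients embed in $R$, so $\beta'\in s\mathcal N(\alpha)$. ∎

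**Corollary 3.** By scale invariance, assume $A=1$. The profiles are the vectors with $v_i,u_j\in\{0,1\}$ and $\rho_e\ge v_iu_j$. They satisfy $v_i+u_j-\rho_e\le1$, which gives the outer bound.

Conversely, the stated inequalities imply $r_i,c_j\le1$. Let $\xi$ be uniform on $[0,1]$, and put $v_i=\mathbf 1[\xi<r_i]$ and $u_j=\mathbf 1[\xi>1-c_j]$. Their means are $r_i$ and $c_j$, and

$$\mathbb E\,v_iu_j=(r_i+c_j-1)^+\le d_e .$$

Hence $(r,c,d)\in\mathcal P$. ∎

The last two corollaries use one further lemma.

**Lemma 11.** *Consider a bipartite quiver with $m$ sources of dimension $A$, $n$ sinks of dimension $B$, and $\ell$ arrows. Suppose its automorphism group is transitive on the sources and on the sinks, and $mA^2+nB^2\le\ell AB$. Then every subrepresentation $S$ of a general representation satisfies*

$$\frac{\sum_i\dim S_i}{mA}+\frac{\sum_j\operatorname{codim}S_j}{nB}\le1 .$$

*Proof.* The maximizers of the left side are closed under sums and intersections, so there is a unique largest one. The set of dimension vectors of subrepresentations is invariant under the automorphism group. The largest maximizer therefore has a common dimension $xA$ at all sources and a common codimension $yB$ at all sinks. By (1),

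$$mA^2x(1-x)+nB^2y(1-y)\ge\ell AB\,xy\ge(mA^2+nB^2)xy .$$

Thus $(mA^2x+nB^2y)(1-x-y)\ge0$, which gives $x+y\le1$. ∎

Below, $\Sigma$ denotes $\sum_ed_e$. A profile that is constant across transmitters, receivers and links is written as a triple of numbers.

**Corollary 4.** By duality it suffices to treat the uplink. Write $(r,c,d)$ as an average of profiles. Each profile used has $\rho_e=0$ on the inter-cell links. Its spaces $V_i$ and $U_j^\perp$ therefore form a subrepresentation of the bipartite quiver of those links. Lemma 11, with $m=GK$, $n=G$ and $\ell=GK(G-1)$, gives

$$\frac{\Sigma}{GKA}+\frac{\Sigma}{GB}\le1 .$$

This is the required upper bound. It is attained by mixing the profiles $(A,0,0)$ and $(0,B,0)$ with weights $B/(KA+B)$ and $KA/(KA+B)$, and then raising $\rho$ on the direct links. ∎

**Corollary 5.** Suppose $MA^2+B^2\le MAB$. For a profile and a fixed receiver $j$, the spaces $V_i\cap H_e^{-1}(U_j^\perp)$ have dimension at least $v_i-\rho_e$. Apply Lemma 11 to the $M$ links at $j$, average over profiles, and sum over $j$. This gives

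$$\frac{(N-1)\Sigma}{MA}+\frac{\Sigma}{B}\le N,$$

which is the required upper bound.

Put $d_0=AB/(MA+(N-1)B)$. Mix the profiles $(A,B,A)$, $(A,0,0)$ and $(0,B,0)$ with weights $d_0/A$, $(N-1)d_0/A$ and $1-Nd_0/A$. The last weight is nonnegative because $B\le MA$. The average is $(Nd_0,Md_0,d_0)$, so every message can have DoF $d_0$.

Now suppose $1\le B/A\le1+1/(N(M-1))$. Each $H_e$ is injective, so every profile satisfies $v_i+u_j-\rho_e\le B$. Averaging and summing over the links gives $(M+N-1)\Sigma\le MNB$.

Put $t=MA-(M-1)B$, so that $t\ge(N-1)A/N$. At each receiver, the images of the $M$ channel matrices share a $t$-dimensional subspace. Taking $U_j$ to be its annihilator gives the profile $(A,B-t,A-t)$.

Put $d_0=B/(M+N-1)$. Mix this profile with $(A,B,A)$ and $(0,B,0)$, using the weights

$$\frac{(N-1)d_0}{t},\qquad\frac{Nd_0}{A}-\frac{(N-1)d_0}{t},\qquad1-\frac{Nd_0}{A}.$$

They are nonnegative by the bound on $t$ and because $NB\le(N+1)A$. The average is again $(Nd_0,Md_0,d_0)$. ∎
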